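\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fPic}{\mathfrak{Pic}}
\newcommand{\vir}{\mathrm{vir}}
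\newcommand{\BM}{\mathrm{H}^{\mathrm{BM}}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\rank}{rank}

\title[Uniform tautological generation]{Uniform tautological generation for moduli of bundles on arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cohomology of a projective moduli space of stable sheaves on a K3 or del Pezzo surface is generated by tautological classes. This fails for general surfaces.
We prove that, on every smooth projective surface and in every rank, it holds up to a universal denominator.
Let $\Delta$ be the discriminant of the Chern roots of the universal bundle at a point.
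For coprime rank and degree, a fixed power of $\Delta$, independent of the second Chern class, makes every algebraic cycle on the moduli space of sufficiently stable bundles tautological.

By dimensional reduction, the same holds for classes in the cohomological Donaldson--Thomas theory of an arbitrary local surface.
In rank two we deduce a Lefschetz type theorem whose range stops a bounded distance from the middle degree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Let $S$ be a smooth projective surface. Kinjo's dimensional reduction theorem \cite{Kin} identifies the cohomological Donaldson--Thomas invariants of the Calabi--Yau $3$-fold $\Tot_S(\omega_S)$ with the Borel--Moore homology of the moduli stack of sheaves on $S$.
Much of the formal structure anticipated in \cite{Kin} is now in place. The Hall algebra of a Calabi--Yau $3$-fold was constructed in \cite{KPS}, and it is compared with the two-dimensional Hall algebra of Kapranov--Vasserot \cite{KV} in \cite{DHKSV}.
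It remains to say what these homology groups contain.

The obvious classes are the \emph{tautological} ones, obtained by capping the virtual fundamental class with characteristic classes of the universal sheaf.
Ellingsrud--Str\o mme \cite{ES}, Beauville \cite{Bea} and Markman \cite{Mar1, Mar2} showed that there are no other classes on smooth projective moduli spaces of stable sheaves over Poisson surfaces. See \cite{Bul} for Chow motives, and \cite{DHKSV} for an extension to non-primitive classes on symplectic surfaces.
The classical proofs write the diagonal as a Chern class of $\RHom(E,E')$, and they depend on controlling $\Ext^2(E,E')=\Hom(E',E\otimes\omega_S)^\vee$.
This control is lost when $\omega_S$ is positive, and the conclusion fails already for Enriques surfaces (Remark \ref{rem:enriques}).
For arbitrary surfaces, Li \cite{Li} determined the first two Betti numbers in rank two, and Mellit--Minets--Schiffmann--Vasserot \cite{MMSV} described how Hecke operators at points act on the tautological subspace.
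We know of no earlier result which controls the non-tautological classes in all degrees. The aim of this paper is to prove one.

\subsection{Tautological generation}
Fix an ample divisor $H$, an integer $r\geq 2$ and a line bundle $L$ with $\gcd(r,L\cdot H)=1$.
Let $M=M(n)$ be the projective moduli space of stable sheaves with rank $r$, determinant $L$ and $c_2=n$, and let $\cE$ be a universal sheaf.
We fix a sufficiently ample curve $C$, independent of $n$. Let $M^\circ\subset M$ be the open set of vector bundles $E$ such that
\begin{align}\label{eq:deep}
\mu(F)<\mu(E)-C\cdot H\qquad\text{for all $F\subset E$ with $0<\rank F<r$.}
\end{align}
The stable bundles which violate \eqref{eq:deep} form a subset whose codimension tends to infinity with $n$ (see \cite[\S 4.5]{HL}).
For a point $p\in C$, let $a_1,\ldots,a_r$ be the Chern roots of $\cE|_{\{p\}\times M^\circ}$, and put
\[
\Delta\coloneqq\prod_{i<j}(a_i-a_j)^2 .
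\]
We call a class in $\BM_i$ \emph{pure} if it lies in the lowest weight part $W_{-i}\BM_i$. Our main result is the following.

\begin{thm*}[Theorem \ref{thm:main} and Corollary \ref{cor:scheme}]
There is an integer $K$, independent of $n$, such that $\Delta^K\cap x$ is tautological for every $x\in\CH_*(M^\circ)_\Q$ and for every pure class $x\in\BM_*(M^\circ;\Q)$.
\end{thm*}

No assumption is made on $S$, and $M^\circ$ may be singular or of excess dimension.
For a single $n$ the class $\Delta$ is nilpotent, so the content of the theorem is the uniformity of $K$. By the work of Taubes \cite{Tau}, no fixed power of $\Delta$ vanishes on the moduli spaces of stable bundles for all $n$.
The statement resembles a familiar property of a hypersurface in projective space, whose primitive classes are killed by the hyperplane class whatever the dimension.
Corollary \ref{cor:DT} gives the version for local surfaces.

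In rank two, $\Delta$ can be replaced by an ample class. This has the following consequence.

\begin{thm*}[Corollary \ref{cor:lefschetz}]
Let $r=2$. There is an integer $K$, independent of $n$, such that every pure class in $\BM_i(M^\circ;\Q)$ with $i\leq\vdim M-K$ is tautological.
\end{thm*}

These results do not determine the whole homology of $M$. They say nothing about classes supported on $M\setminus M^\circ$, and our constant $K$ is not explicit.

\subsection{Hecke operators along a curve}
The proof factors the operator $\Delta^K$ through a different moduli space, and has two parts.

The first concerns modifications $E\subset E'$ whose quotient is a line bundle on $C$. Here the slope of $E'$ is so large that $\Ext^2(E,E')=0$. The Porteous formula then shows that the corresponding Hecke operator has tautological image (Theorem \ref{thm:hecke}).
This is the argument of \cite{ES, Bea}, applied to a Hecke correspondence instead of the diagonal. In rank one, such degeneracy loci were studied by Carlsson--Okounkov \cite{CO} and Gholampour--Thomas \cite{GT}. The statement is analogous to the vanishing of averaging functors of large degree in \cite{FGV}.

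The second part is an identity in the Hall algebra of sheaves supported on $C$, an algebra of the kind studied in \cite{DPSSV}. The stack of rank $r$ bundles on $C$ acts as the twist $E\mapsto E(-C)$, which is invertible.
We show that a fixed multiple of its fundamental class is a sum of Hall products with a line bundle as a factor (Proposition \ref{prop:identity}).
To obtain uniformity we use the method of Atiyah--Bott \cite{AB}, applied to the truncated Harder--Narasimhan filtrations of Lafforgue \cite{Laf}.

\subsection{Plan of the paper}
In Section \ref{sec:prelim} we introduce the moduli stacks and Hecke operators.
In Section \ref{sec:hecke} we treat modifications by a line bundle on $C$.
In Section \ref{sec:curve} we prove the identity for sheaves supported on $C$.
In Section \ref{sec:app} we prove the main theorem and give applications.

\medskip
\textbf{Notation and convention}.
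\begin{itemize}
\item We work over $\mathbb{C}$, and $S$ is connected.
\item $A_*$ denotes either Chow groups or Borel--Moore homology, with rational coefficients. Both depend only on the reduced classical truncation of a derived stack.
\item $\Tot(V)$ is the derived stack of sections of a perfect complex $V$.
\item A constant is \emph{uniform} if it depends only on $S,H,r,L,C$ and $p$.
\end{itemize}

\section{Moduli stacks and Hecke operators}\label{sec:prelim}

\subsection{Intersection theory}
We apply $A_*$ to quotient stacks of finite type. A quasi-smooth morphism $q$, and each of its base changes, has a Gysin map $q^!$. Gysin maps are compatible with composition. They commute with one another, with proper pushforward and with Chern classes \cite{Kha}.

Let a torus $T$ act on a quasi-projective scheme $X$, and let $T'\subset T$ be a subtorus. We write a subscript $\mathrm{loc}$ for inverting all characters which are non-trivial on $T'$.
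The localization theorem \cite{EG, AKLPR1} says that pushforward gives
\[
A^T_*(X^{T'})_{\mathrm{loc}}\cong A^T_*(X)_{\mathrm{loc}}.
\]
If $Z\subset X^{T'}$ is open and closed, the \emph{constant term} $\CT_Z(c)\in A_*^T(Z)_{\mathrm{loc}}$ is the $Z$-component of $c\in A^T_*(X)$. It commutes with Chern classes and is compatible with proper pushforward.
The map $A^T_*(Z)\to A^T_*(Z)_{\mathrm{loc}}$ is injective, because $T'$ acts trivially on $Z$.
For a quasi-smooth derived scheme $X$, the virtual localization formula \cite{GP, AKLPR2} reads
\begin{align}\label{eq:vloc}
\CT_Z[X]^\vir=e(N^\vir)^{-1}\cap[Z]^\vir,
\end{align}
where $N^\vir$ is the part of the tangent complex with non-zero $T'$-weights.

\subsection{Moduli stacks}
Choose a multiple $m$ of $r$ and a smooth very ample curve $C\in|mH|$ such that
\begin{align}\label{eq:curve}
\mathrm{H}^1(\cO_S(C))=\mathrm{H}^2(\cO_S(C))=0,\qquad C\cdot H>rK_S\cdot H .
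\end{align}
Fix $p\in C$. Let $g$ be the genus of $C$, and put
\[
N=\cO_C(C),\qquad\kappa=K_S\cdot C,\qquad\nu=\max(\kappa,0).
\]

The derived stack of coherent sheaves on $S$ has a determinant map to the derived Picard stack, which is additive in exact sequences \cite{STV}. By sheaves \emph{with determinant $L$} we mean the derived base change along the map from $B\Gm$ given by $\Lambda\mapsto L\boxtimes\Lambda$.
Let $\fM$ be the derived stack of torsion-free sheaves with rank $r$, determinant $L$ and $c_2=n$. It is quasi-smooth, and we denote its universal sheaf by $\cE$ as well.
We use two quasi-compact open substacks
\[
\fM^\circ\subset\fM^+\subset\fM .
\]
The first consists of the vector bundles satisfying \eqref{eq:deep}. The second is defined by $\mu_{\max}(E)\leq\mu(E)+rC\cdot H$.
Since rank and degree are coprime, $\fM^\circ=M^\circ\times B\Gm$ by \cite[Corollary 4.6.7]{HL}.

\begin{dfn}
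The \emph{tautological subspace} $R\subset A_*(\fM^\circ)$ is spanned by the pushforwards along $S^k\times\fM^\circ\to\fM^\circ$ of the classes
\[
\ch_{j_1}(\cE_1)\cdots\ch_{j_k}(\cE_k)\cap(\zeta\times[\fM^\circ]^\vir),\qquad k\geq0,\ \zeta\in A_*(S^k).
\]
Here $\cE_i$ is the pullback of $\cE$ using the $i$-th factor. Tautological classes on $M^\circ$ are defined in the same way.
\end{dfn}

The subspace $R$ is preserved by the Chern classes of $\cE_z=\cE|_{\{z\}\times\fM^\circ}$ for every $z\in S$. In homology, $R$ is obtained by capping the virtual class with the ring generated by the K\"unneth components of $\ch(\cE)$.

\begin{lem}\label{lem:stable}
Let $E\in\fM^\circ$, and let $E'$ be a torsion-free sheaf with rank $r$ and determinant $L(C)$.
\begin{itemize}
\item[(i)] If $E\subset E'\subset E(C)$, then $E'$ is stable.
\item[(ii)] If $E'$ is stable, then $\Ext^2(E,E')=0$, and every non-zero map $E\to E'$ is injective with pure one-dimensional cokernel.
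\end{itemize}
\end{lem}

\begin{proof}
We have $\mu(E')=\mu(E)+C\cdot H/r$. By \eqref{eq:deep}, a subsheaf of $E(C)$ of rank less than $r$ has slope less than $\mu(E)$. This proves (i).

By \eqref{eq:curve} we have $\mu(E')>\mu(E\otimes\omega_S)$, so $\Hom(E',E\otimes\omega_S)=0$ and hence $\Ext^2(E,E')=0$.
Suppose a non-zero map $E\to E'$ has a kernel of rank $s>0$. By \eqref{eq:deep} its image has slope greater than
\[
\mu(E)+\tfrac{s}{r-s}\,C\cdot H>\mu(E'),
\]
which is impossible. Finally $\Ext^1(\cO_z,E)=0$ for every point $z$ and $E'$ is torsion-free, so the cokernel has no zero-dimensional subsheaf.
\end{proof}

\subsection{Hecke operators}
We use the derived stacks of exact sequences and flags of \cite{KV, PS}. Consider sequences
\[
0\to E\to E'\to G\to0
\]
with $E'$ torsion-free and $\dim G\leq1$. Let $q$ be the map which remembers $(E',G)$, and $\pi$ the map which remembers $E$.
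Via $q$, the stack of such sequences is open in $\Tot(\RHom(E',G))$. Since $\Ext^2(E',G)=\Hom(G,E'\otimes\omega_S)^\vee=0$, the map $q$ is quasi-smooth.
Given a class $x$ on a stack of sheaves $E'$ and a class $\gamma$ on a stack of sheaves $G$, we put
\[
x\star\gamma\coloneqq\pi_*q^!(x\times\gamma).
\]
In each case below, $\pi$ is a relative Quot scheme up to nilpotents, hence proper.

\section{Modifications by a line bundle}\label{sec:hecke}

Let $\fPic^d$ be the stack of line bundles $G$ of degree $d$ on $C$. It carries the classes
\[
a=c_1(G|_p),\qquad\theta=c_1(R\Gamma(G)).
\]
Let $\fN_d$ be the derived stack of stable sheaves with determinant $L(C)$ and with the Chern character of $E\oplus G$, where $E\in\fM$ and $G\in\fPic^d$.
Since $r$ divides $m$, the rank and degree are again coprime. Thus $\fN_d=M'\times B\Gm$ for a projective derived scheme $M'$ with a universal sheaf $\cE'$.
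By Lemma \ref{lem:stable}(i), the class $y\star\gamma\in A_*(\fM^\circ)$ is defined for $y\in A_*(\fN_d)$ and $\gamma\in A_*(\fPic^d)$.

\begin{thm}\label{thm:hecke}
For all $y\in A_*(\fN_d)$ and $j,k\geq0$, we have
\[
y\star(a^j\theta^k\cap[\fPic^d])\in R .
\]
\end{thm}

\begin{proof}
Let $\fP\to\fM^\circ\times\fN_d$ be the derived stack of non-zero maps $E\to E'$. By Lemma \ref{lem:stable}(ii) this morphism is quasi-smooth, hence so is $\fP\to\fN_d$. Let $\tilde y\in A_*(\fP)$ be the Gysin pullback of $y$.
The universal map is injective on every fibre, so its cokernel $\cG$ is a flat family of pure sheaves with determinant $\cO_S(C)$.
Its Fitting support defines a map
\[
\sigma\colon t_0(\fP)\to|C|=\mathbb{P}^\ell .
\]
Write $\cG|_p$ for the derived restriction to $\{p\}\times\fP$. Then $h\coloneqq c_1(\cG|_p)$ is the pullback of the hyperplane class.
We compute the pushforward to $\fM^\circ$ of
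\begin{align}\label{eq:class}
j!\,\ch_{j+1}(\cG|_p)\,h^{\ell-1}\,c_1(R\Gamma(\cG))^k\cap\tilde y
\end{align}
in two ways.

\emph{First computation.} The complex $V=\RHom(\cE,\cE')$ on $\fM^\circ\times M'$ has amplitude $[0,1]$, and $\fP$ is its derived projective bundle of lines. In particular $\fP\to\fM^\circ$ is proper. In $K$-theory we have $\cG=\cE'\otimes\cO_{\fP}(1)-\cE$.
Write $y=\sum_i y_i\times t^i\cap[B\Gm]$ with $y_i\in A_*(M')$. The generator $t$ pulls back to $\xi=c_1(\cO_{\fP}(1))$.

On the classical truncation we can write $V=[V_0\to V_1]$ with $V_i$ locally free. Then $\fP$ is the zero locus of a section of $V_1(1)$ on $\mathbb{P}(V_0)$. Therefore the projection $\varpi\colon\fP\to\fM^\circ\times M'$ satisfies
\[
\varpi_*(\xi^s\cap\varpi^!b)=c_{s+1-\rank V}(-V)\cap b .
\]
It follows that the pushforward of \eqref{eq:class} by $\varpi$ is a sum of classes $P\cap([\fM^\circ]^\vir\times y')$. Here $y'\in A_*(M')$, and $P$ is a polynomial in the Chern characters of $V$, $\cE_p$ and $R\Gamma(\cE)$.
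Apply Grothendieck--Riemann--Roch to each factor of each monomial of $P$, and push forward along the projective scheme $M'$. The result lies in $R$.

\emph{Second computation.} Let $\mathfrak{J}$ be the derived stack of sheaves with determinant $\cO_S(C)$ which are line bundles of degree $d$ on smooth members of $|C|$.
We claim that $\mathfrak{J}$ is smooth. Take $G\in\mathfrak{J}$ with support $C'$.
The trace $\Ext^1(G,G)\to\mathrm{H}^1(\cO_S)$ is surjective, since $\mathrm{H}^1(\cO_S(C))=0$ and line bundles on curves are unobstructed.
The trace $\Ext^2(G,G)\to\mathrm{H}^2(\cO_S)$ is dual to $\mathrm{H}^0(\omega_S)\to\mathrm{H}^0(\omega_S|_{C'})$, which is bijective by \eqref{eq:curve}.
This proves the claim. Hence $\mathfrak{J}$ is the classical relative Picard stack over the locus of smooth curves in $|C|$.

By additivity of the determinant, the part of $\fP$ over this locus is the derived stack of surjections $E'\to G$ with $E'\in\fN_d$, $G\in\mathfrak{J}$ and kernel in $\fM^\circ$. On this open substack we thus have
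\[
\tilde y=q^!(y\times[\mathfrak{J}]).
\]
Let $\Pi_1\subset|C|$ be the hyperplane of curves through $p$, and choose hyperplanes $\Pi_2,\ldots,\Pi_\ell$ with $\bigcap_i\Pi_i=\{C\}$.
The complex $\cG|_p$ is acyclic outside $\sigma^{-1}(\Pi_1)$. Using its localized Chern character \cite[\S 18.1]{Ful} and the divisors $\Pi_2,\ldots,\Pi_\ell$, we refine \eqref{eq:class} to a class on $\sigma^{-1}(C)$. The refined class can be computed on the above open substack.

On $\mathfrak{J}$, the complex $\cG|_p$ is the pushforward of a line bundle on the divisor lying over $\Pi_1$, and this line bundle restricts to $G|_p$ on $\fPic^d$. Moreover $h$ vanishes on $\sigma^{-1}(C)$. So the refined class is
\[
q^!(y\times a^j\theta^k\cap[\fPic^d]).
\]
Its pushforward is the class in the statement.
\end{proof}

\section{Sheaves on a multiple curve}\label{sec:curve}

Let $\fG(s,\chi)$ be the classical stack of pure one-dimensional $\cO_{sC}$-modules with multiplicity $s$ along $C$ and Euler characteristic $\chi$.
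Choose a smooth curve $D\subset S$ meeting $C$ transversally and passing through $p$. For $\cG\in\fG(s,\chi)$, let $\cG_p$ be the summand of $\cG\otimes\cO_D$ supported at $p$.
This defines a vector bundle of rank $s$ on $\fG(s,\chi)$. It is additive in exact sequences, and it is the usual fibre when $\cG$ is a vector bundle on $C$.

From now on we put
\[
\chi=\chi(E(C)|_C)\quad(E\in\fM^\circ),\qquad\fG=\fG(r,\chi).
\]
The stack $\fG$ does not depend on $n$, but it is not quasi-compact. It contains as a closed substack the smooth stack $\fB$ of vector bundles on $C$ with rank $r$ and Euler characteristic $\chi$.
We write $\Delta$ also for the discriminant of the Chern roots of $\cG_p$. When $r=2$ we put
\[
\eta\coloneqq2\chi\,c_1(\cG_p)-4c_1(R\Gamma(\cG)).
\]
Throughout this section, $\alpha$ denotes either $\Delta$ or, if $r=2$, the class $\eta$. A homology class is called \emph{torsion} if some power of $\Delta$ kills it.

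\subsection{Torsion classes}
Let $\fU$ be a quasi-compact open substack of $\prod_i\fG(s_i,\chi_i)$, where $\sum s_i=r$ and $\sum\chi_i=\chi$. We define $\Delta$ and $\alpha$ on $\fU$ using the direct sum $\cG=\bigoplus G_i$.
For $t\gg0$, choosing bases of the spaces $\mathrm{H}^0(G_i(tH))$ presents $\fU$ as the quotient of a quasi-projective scheme $X$ by a product of general linear groups. Let $T$ be the diagonal torus.
The map $[X/T]\to\fU$ is an affine bundle over a flag bundle. Hence
\begin{align}\label{eq:free}
\text{$A^T_*(X)$ is a finite direct sum of copies of $A_*(\fU)$,}
\end{align}
compatibly with Chern classes from $\fU$, and pullback to $A^T_*(X)$ is injective.

The stabilizer in $T$ of a point of $X$ is the torus which scales the summands of some decomposition of $\cG$. We call the point \emph{regular} if there are $r$ summands, so that
\[
\cG=V_1\oplus\cdots\oplus V_r
\]
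with $V_i$ line bundles on $C$.
The regular points form finitely many disjoint closed subsets $F$, which we call the \emph{regular components}. On each $F$ the stabilizer $T_F$ and the degrees $e_i=\deg V_i$ are constant, and $F$ is open and closed in $X^{T_F}$.

\begin{lem}\label{lem:bounded}
A class $c\in A_*(\fU)$ is torsion if and only if $\CT_F(c)=0$ for every regular component $F$. Some power of $\alpha$ kills all torsion classes in $A_*(\fU)$.
\end{lem}

\begin{proof}
Stratify $X$ by the stabilizer $T'$ and the multiplicities of the summands. The quotient of a stratum by $T$ is $Y\times BT'$ for an algebraic space $Y$ of finite type. On it, $\Delta$ and $\alpha$ differ from their restrictions to $BT'$ by nilpotent operators.

On a regular component, the restriction of $\Delta$ is a product of non-trivial characters. So $\Delta$ is invertible on $A^T_*(F)_{\mathrm{loc}}$, and torsion classes have $\CT_F=0$.

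On any other stratum $\cG_p$ has a repeated weight, so the restriction of $\Delta$ is zero. If $r=2$, then $T'$ acts there by scalars, and the restriction of $\eta$ is zero too.
By the localization sequences, some power $\alpha^k$ kills the equivariant homology of $X\setminus\bigcup F$.
Thus for any $c$, the class $\alpha^k\cap c$ is a sum of pushforwards of classes $c_F\in A^T_*(F)$. As the components $F$ are disjoint, $c_F$ maps to $\alpha^k\cap\CT_F(c)$ in $A^T_*(F)_{\mathrm{loc}}$.
If all $\CT_F(c)$ vanish, we conclude that $\alpha^k\cap c=0$. This proves both assertions.
\end{proof}

We now make the exponent independent of $\fU$. Let $P_\cG\colon\{0,\ldots,r\}\to\Q$ be the Harder--Narasimhan polygon of $\cG\in\fG$, with respect to the slope given by Euler characteristic divided by multiplicity. We define the \emph{type} of $\cG$ to be the least concave function which is at least
\[
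\widetilde P_\cG(s)\coloneqq P_\cG(s)+\nu s^2/2 .
\]
Since $P_\cG$ is upper semicontinuous, the sheaves of type at most $\rho$ form an open substack $\fG^{\leq\rho}$. It is quasi-compact because the maximal slope is bounded on it. Every quasi-compact subset of $\fG$ lies in some $\fG^{\leq\rho}$.

\begin{prop}\label{prop:uniform}
There is a uniform $K_0$ such that $\alpha^{K_0}$ kills all torsion classes in $A_*(\fG^{\leq\rho})$, for every $\rho$.
\end{prop}

\begin{proof}
\emph{Step 1: the strata.} Let $\fG^b(s,\chi')\subset\fG(s,\chi')$ be the quasi-compact open substack on which $\widetilde P$ lies on or below its chord.
Let $\cG$ have type $\rho$. At an interior vertex of $\rho$, the second difference of $\widetilde P_\cG$ is negative. Hence the slope of $P_\cG$ drops there by more than $\nu$.
The corresponding terms of the Harder--Narasimhan filtration form a filtration whose graded pieces $G_i$ lie in $\fG^b(s_i,\chi_i)$, with $(s_i,\chi_i)$ determined by $\rho$.

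Conversely, take any $G_i\in\fG^b(s_i,\chi_i)$. The same inequality for second differences gives
\[
\mu_{\min}(G_i)>\mu_{\max}(G_{i+1})+\nu .
\]
So every iterated extension of the $G_i$ has type $\rho$. Tensoring with $\omega_S$ raises slopes by $\kappa\leq\nu$. Therefore
\[
\Ext^2_S(G_j,G_i)=\Hom(G_i,G_j\otimes\omega_S)^\vee=0\qquad(i<j).
\]
Hence the stack $\fS_\rho$ of such filtered sheaves is an iterated vector bundle stack over
\[
\fZ_\rho\coloneqq\prod_i\fG^b(s_i,\chi_i).
\]
If a sheaf in $\fG^{\leq\rho}$ has any filtration with the invariants $(s_i,\chi_i)$, then its type is $\rho$ and the filtration is the one above. So $\fS_\rho\to\fG^{\leq\rho}$ is representable, proper and injective, with image the stratum of type $\rho$.

\emph{Step 2: the constant.} Tensoring with $\cO_S(H)$ preserves the substacks $\fG^b$ and the Chern classes of $\cG_p$. So there are only finitely many pairs $(\fZ_\rho,\Delta)$ up to isomorphism.
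For $r=2$, the stack $\fZ_\rho$ is either $\fG^b(2,\chi)$ or a product of two Picard stacks, and the latter carries no torsion.
By Lemma \ref{lem:bounded}, there is a uniform $K_0$ such that $\alpha^{K_0}$ kills the torsion of $A_*(\fZ_\rho)$ for all $\rho$.

\emph{Step 3: a constant term for each stratum.} Let $X$ present $\fG^{\leq\rho}$ as above. Divide the basis into blocks of sizes $h^0(G_i(tH))$, and let $T'\subset T$ be the torus which scales the blocks.
Let $Z\subset X^{T'}$ be the open and closed subset where the summands have invariants $(s_i,\chi_i)$. By Step 1, $Z$ is a presentation of $\fZ_\rho$. Thus Step 2 and \eqref{eq:free} give
\begin{align}\label{eq:ctzero}
\CT_Z(\alpha^{K_0}\cap c)=0\qquad\text{for every torsion class $c$.}
\end{align}

We claim that pushforward from $\fS_\rho$ followed by $\CT_Z$ is injective.
Any $w\in A_*(\fS_\rho)$ is the pullback of some $w_0\in A_*(\fZ_\rho)$. Put $Y=\fS_\rho\times_\fG X$, and let $\iota\colon Z\to Y$ be given by the split filtrations.
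Both $[Y/T]$ and $[Z/T]$ are smooth over $\fZ_\rho$. So $\iota$ is a regular embedding, and $\iota^!w$ is the pullback of $w_0$.
If the constant term of $w$ vanishes, then in $A^T_*(Y)_{\mathrm{loc}}$ the class $w$ comes from fixed components disjoint from $Z$. Hence $\iota^!w=0$ in $A^T_*(Z)_{\mathrm{loc}}$. This gives $w_0=0$ and proves the claim.

\emph{Step 4: induction.} Let $c\in A_*(\fG^{\leq\rho})$ be torsion. Enumerate the types which occur as $\rho_1,\rho_2,\ldots$, compatibly with the partial order, and put $\fU_k=\bigcup_{i\leq k}\fG^{\leq\rho_i}$.
Suppose $\alpha^{K_0}\cap c$ vanishes on $\fU_{k-1}$. Then on $\fU_k$ it is the pushforward of some $w\in A_*(\fS_{\rho_k})$.
Restrict to $\fG^{\leq\rho_k}$. By \eqref{eq:ctzero} and the claim, $w=0$. So $\alpha^{K_0}\cap c$ vanishes on every $\fU_k$.
\end{proof}

\subsection{Hall products with a line bundle}
Fix $\fU=\fG^{\leq\rho}$, with a presentation $X$ as above. We write $[\fB]$ for the fundamental class of $\fB\cap\fU$, and regard classes on $\fB\cap\fU$ as classes on $\fU$.

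Let $\fQ_d$ be the smooth stack of coherent sheaves on $C$ with rank $r-1$ and Euler characteristic $\chi-(d+1-g)$.
Let $\fF_d$ be the derived stack of extensions \emph{on the surface $S$}
\[
0\to G\to\cG\to Q\to0,\qquad G\in\fPic^d,\quad Q\in\fQ_d,\quad\cG\in\fU .
\]
It is open in $\Tot(\RHom_S(Q,G)[1])$ over $\fPic^d\times\fQ_d$, hence quasi-smooth. Its truncation is projective over $\fU$.

Let $\tau$ be a polynomial in $a$, $\theta$ and Chern classes of perfect complexes on $\fQ_d$. We denote by $\mathsf{H}_d(\tau)\in A_*(\fU)$ the pushforward of $\tau\cap[\fF_d]^\vir$, and by
\[
J\subset A_*(\fU)
\]
the span of all these classes.
By additivity, the Chern classes of $\cG_p$ and $c_1(R\Gamma(\cG))$ pull back to such polynomials. Therefore $J$ is preserved by $\Delta$ and $\eta$.

Choose a divisor $\sum_zk_z\,z$ on $C$ representing $\omega_S|_C$, so that $\sum k_z=\kappa$. On a regular component $F$ put
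\[
a_i(z)=c_1(V_i|_z),\qquad\delta_i(z)=\prod_{j\neq i}(a_i(z)-a_j(z)).
\]

\begin{lem}\label{lem:ct}
Let $\tau(a)$ be a polynomial in $a$ and the Chern classes of $\cG_p$, and let $f\colon\mathbb{Z}\to\Q$ be any function. There is a class $c\in J$ such that for every regular component $F$,
\[
\CT_F(c)=\Bigl(\sum_{i=1}^rf(e_i)\,\tau(a_i(p))\prod_z\delta_i(z)^{k_z}\Bigr)\cap\CT_F[\fB].
\]
\end{lem}

\begin{proof}
We apply \eqref{eq:vloc} to the frame bundles of $R\Gamma(\cG(tH))$ over $\fB$ and over $\fF_d$. The frames contribute the same factor to both, and we omit it.

Let $\Lambda$ be a line bundle on $C\times F$ of non-zero weight, and put $\lambda(z)=c_1(\Lambda|_z)$. For a divisor $B=\sum b_z\,z$ write $\lambda(B)=\prod\lambda(z)^{b_z}$. The Euler classes satisfy
\begin{gather}
e(R\Gamma(\Lambda(B)))=\lambda(B)\,e(R\Gamma(\Lambda)),\label{eq:twist}\\
e(R\Gamma(\Lambda))\,e(R\Gamma(\Lambda^{-1}))=(-1)^{\deg\Lambda+g-1}\lambda(K_C)^{-1}.\label{eq:serre}
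\end{gather}
The first follows by adding one point at a time. The second follows from the first and Serre duality.
The normal complex for $\fB$ is
\[
N_\fB=\sum_{j\neq l}\RHom_C(V_j,V_l)[1].
\]

A $T_F$-fixed point of $\fF_d$ over $F$ is a subsheaf $G=V_i(-B)\subset V_i$, for some $i$ and some effective divisor $B$ of degree $k=e_i-d$. Then $Q=W\oplus\bigoplus_{j\neq i}V_j$ with $W=V_i|_B$.
Recall the triangle, for sheaves on $C$,
\begin{align}\label{eq:triangle}
\RHom_C(-,G)\to\RHom_S(-,G)\to\RHom_C(-,G\otimes N)[-1].
\end{align}
The weight zero part of $\RHom_S(Q,G)$ is $\RHom_S(W,G)$. By \eqref{eq:triangle}, its cohomology consists of the vector bundles $\Ext^1_C(W,G)$ in degree one and $\Ext^1_C(W,G\otimes N)$ in degree two.
So the fixed component is the smooth scheme $F\times\Sym^kC$, and its obstruction bundle is
\[
\Ext^1_C(W,G\otimes N)=\Ext^1_C(\cO_B,N(-B)).
\]
This bundle has rank $k$ and is pulled back from $\Sym^kC$. The virtual class of the fixed component is therefore $[F]\times\zeta_k$, where $\zeta_k$ is a zero-cycle on $\Sym^kC$ and $\deg\zeta_0=1$.
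Consequently we need the remaining classes only on slices $F\times\{B\}$. There $a=a_i(p)$, and the virtual normal complex $N_i$ is
\begin{multline*}
\sum_{j\neq l,\ j,l\neq i}\RHom_C(V_j,V_l)[1]\\
+\sum_{j\neq i}\bigl(\RHom_C(W,V_j)+\RHom_C(V_j,W)+\RHom_S(V_j,G)\bigr)[1].
\end{multline*}
For each $j$, the two terms involving $W$ have total Euler class $(-1)^k$. By \eqref{eq:triangle} and \eqref{eq:twist}, the terms involving $G$ contribute $\delta_i(N)$ in total.
By \eqref{eq:serre}, the terms of $N_\fB$ involving the index $i$ contribute $\pm\delta_i(K_C)$. The sign depends only on $\sum_{j\neq i}(e_i-e_j)=re_i-\sum_je_j$, and $\sum_je_j$ is fixed.
Since $K_C-N$ represents $\omega_S|_C$, we obtain
\[
e(N_\fB)/e(N_i)=\pm\prod_z\delta_i(z)^{k_z},
\]
with a sign depending only on $d$ and $e_i$. Hence
\[
\CT_F(\mathsf{H}_d(\tau))=\Bigl(\sum_i\epsilon(d,e_i)\,\tau(a_i(p))\prod_z\delta_i(z)^{k_z}\Bigr)\cap\CT_F[\fB].
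\]
Here $\epsilon(d,e)=\pm\deg\zeta_{e-d}$ for $e\geq d$, and $\epsilon(d,e)=0$ for $e<d$.

Let $I\subset\mathbb{Z}$ be a finite interval containing all degrees $e_i$ which occur in $\fU$. The matrix $(\epsilon(d,e))_{d,e\in I}$ is triangular with diagonal entries $\pm1$.
So there are $b_d\in\Q$ with $\sum_db_d\,\epsilon(d,e)=f(e)$ for all $e\in I$. Take $c=\sum_db_d\mathsf{H}_d(\tau)$.
\end{proof}

The coefficients $b_d$ depend on $\fU$. What matters is that they are numbers, so they introduce no denominators.

Let $\Xi\subset C$ consist of $p$ and the points with $k_z\neq0$. Let $\mathcal{V}$ be the universal bundle on $C\times\fB$.

\begin{prop}\label{prop:identity}
There are a uniform integer $K$ and polynomials $\Phi,\Psi$ in the Chern classes of the bundles $\mathcal{V}|_z$, $z\in\Xi$, such that for every $\fU=\fG^{\leq\rho}$ we have
\[
\Phi\cap[\fB]\in J,\qquad\Psi\Phi\cap[\fB]=\Delta^K\cap[\fB]\quad\text{in }A_*(\fU).
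\]
\end{prop}

\begin{proof}
The difference $a_i(z)-a_i(p)$ is pulled back from the $g$-dimensional variety $\Pic^{e_i}(C)$. So the ring
\[
\mathcal{A}=\Q[a_i(z)\mid1\leq i\leq r,\ z\in\Xi][\Delta^{-1}]\big/\bigl((a_i(z)-a_i(p))^{g+1}\bigr)
\]
acts on every $A^T_*(F)_{\mathrm{loc}}$.
Let $\mathcal{A}_0$ be the subring generated by $\Delta^{-1}$ and the coefficients of the polynomials $\phi_z(u)=\prod_i(u-a_i(z))$.

We claim that $\mathcal{A}_0$ is the whole ring of invariants for the symmetric group permuting the indices $i$.
In $\mathcal{A}_0[u]/(\phi_p)$, the element $\phi_z(u)$ is nilpotent and $\phi_z'(u)$ is a unit. By Hensel's lemma, $\phi_z$ has a root $\psi_z(u)$ congruent to $u$ modulo nilpotents.
Uniqueness in Hensel's lemma, applied in $\mathcal{A}$, gives $a_i(z)=\psi_z(a_i(p))$. So $\mathcal{A}$ is generated over $\mathcal{A}_0$ by the elements $a_i(p)$, and the claim follows by averaging.

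The polynomial $\Delta^\nu\delta_i(p)^{-\kappa}$ is symmetric in the variables $a_j(p)$ with $j\neq i$. It therefore equals $\tau(a_i(p))$ for a polynomial $\tau$ as in Lemma \ref{lem:ct}. The invariant element
\[
\Phi_0=\frac1r\sum_i\tau(a_i(p))\prod_z\delta_i(z)^{k_z}
\]
is congruent to $\Delta^\nu$ modulo nilpotents, so it is a unit of $\mathcal{A}_0$.
For some uniform $k$, the elements $\Delta^k\Phi_0$ and $\Delta^k\Phi_0^{-1}$ are represented by polynomials $\Phi_1$ and $\Psi$ in the Chern classes of the bundles $\mathcal{V}|_z$.

Take $c\in J$ from Lemma \ref{lem:ct} with $f=1/r$. The two classes
\[
\Phi_1\cap[\fB]-\Delta^k\cap c,\qquad(\Psi\Phi_1-\Delta^{2k})\cap[\fB]
\]
have zero constant term on every regular component. By Lemma \ref{lem:bounded} and Proposition \ref{prop:uniform}, both are killed by $\Delta^{K_0}$. Put $\Phi=\Delta^{K_0}\Phi_1$ and $K=K_0+2k$.
\end{proof}

\begin{prop}\label{prop:eta}
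Let $r=2$ and $A_*=\BM_*$. There is a uniform $K$ such that $\eta^K\cap[\fB]\in J$ for every $\fU=\fG^{\leq\rho}$.
\end{prop}

\begin{proof}
In cohomology, $a_i=a_i(z)$ and $\delta_i=\delta_i(z)$ do not depend on $z$. The class $c_1(R\Gamma(V_i))-\chi(V_i)a_i$ comes from $\Pic^{e_i}(C)$.
Put $u(e)=2(e_1+e_2)-4e$; this function does not depend on $F$. For $i=1,2$, the class $\eta-u(e_i)\delta_i$ on $F$ comes from $\Pic^{e_1}(C)\times\Pic^{e_2}(C)$. So its $(2g+1)$-st power is zero.

Put $k=2g+1+\nu$. Dividing $\eta^k$ by this relation gives constants $b_s$, independent of $F$ and $i$, such that on $F$
\[
\eta^k=\sum_{s=0}^{2g}b_s\,\eta^s\cdot\frac12\sum_{i=1}^2u(e_i)^{k-s}\delta_i^{k-s}.
\]
For each $s$, apply Lemma \ref{lem:ct} with $f=u^{k-s}/2$ and $\tau=(2a-c_1(\cG_p))^{k-s-\kappa}$. As $J$ is preserved by $\eta$, we obtain $c\in J$ with the same regular constant terms as $\eta^k\cap[\fB]$.
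By Lemma \ref{lem:bounded} and Proposition \ref{prop:uniform}, the difference is killed by $\eta^{K_0}$.
\end{proof}

\section{The main theorem and applications}\label{sec:app}

\subsection{Tautological generation}
When $r=2$, we write $\eta=c_2(\mathcal{E}nd\,\cE)/[C]\in\mathrm{H}^2(\fM^\circ)$. By Grothendieck--Riemann--Roch, this is the pullback of the class $\eta$ of Section \ref{sec:curve} along $E\mapsto E(C)|_C$.

\begin{thm}\label{thm:main}
There is a uniform $K$ such that for all $n$ and all $x\in A_*(\fM^+)$,
\[
\Delta^K\cap x|_{\fM^\circ}\in R .
\]
If $r=2$ and $A_*=\BM_*$, then also $\eta^K\cap x|_{\fM^\circ}\in R$.
\end{thm}

\begin{proof}
Twisting by $\cO_S(C)$, we regard $x$ as a class on the stack $\fM^+(C)$ of sheaves $E''$ with $E''(-C)\in\fM^+$.
Consider inclusions $E\subset E''$ with $E\in\fM^\circ$, $E''$ torsion-free and $E''/E\in\fG$. They correspond to the subsheaves of the pure sheaf $E(rC)/E$ with a fixed Hilbert polynomial, so they form a projective family over $\fM^\circ$.
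All these $E''$ lie in $\fM^+(C)$, and all the quotients lie in some $\fU=\fG^{\leq\rho}$, which depends on $n$. We obtain a linear map
\[
x\star-\colon A_*(\fU)\to A_*(\fM^\circ).
\]

We first show that for every polynomial $P$ in Chern classes on $\fB$,
\begin{align}\label{eq:unit}
x\star(P\cap[\fB])=P\cap x|_{\fM^\circ},
\end{align}
where on the right $P$ is pulled back along $E\mapsto E(C)|_C$.
For $V\in\fB$ we have $\RHom_S(E'',V)=\RHom_C(E''|_C,V)$. A surjection $E''|_C\to V$ is an isomorphism, since the ranks and Euler characteristics agree, and its kernel on $S$ is $E''(-C)$.
So the derived stack of such surjections with kernel in $\fM^\circ$ projects isomorphically onto the open substack $\fM^\circ(C)\subset\fM^+(C)$. Functoriality of Gysin maps gives \eqref{eq:unit}.

Next we show that
\begin{align}\label{eq:JR}
x\star J\subset R .
\end{align}
Let $\tau=a^j\theta^k\beta$ with $\beta$ pulled back from $\fQ_d$. If $E'\in\fN_d$ and $E'\subset E''\subset E'(C)$ with $E''/E'\in\fQ_d$, then $E''\in\fM^+(C)$. So the class
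\[
y=x\star(\beta\cap[\fQ_d])\in A_*(\fN_d)
\]
is defined, and only a quasi-compact part of $\fQ_d$ is involved.
Let $\mathfrak{W}$ be the derived stack of flags
\[
E\subset E'\subset E'',\qquad E\in\fM^\circ,\quad E'/E\in\fPic^d,\quad E''/E'\in\fQ_d,
\]
over $\fM^+(C)\times\fQ_d\times\fPic^d$. Its structure map is a composite of quasi-smooth maps in two ways.
One may first form the extension $E''/E\in\fF_d$ and then a surjection from $E''$ onto it. Alternatively, one may first form $E'\subset E''$ and then $E\subset E'$; here $E'\in\fN_d$ by Lemma \ref{lem:stable}(i).
Pull back $x\times[\fQ_d]\times[\fPic^d]$ to $\mathfrak{W}$, cap with $\tau$, and push forward to $\fM^\circ$. By base change, the two factorizations give
\[
x\star\mathsf{H}_d(\tau)=y\star(a^j\theta^k\cap[\fPic^d]).
\]
The right hand side is tautological by Theorem \ref{thm:hecke}. This proves \eqref{eq:JR}.

By Proposition \ref{prop:identity}, \eqref{eq:unit} and \eqref{eq:JR}, we have
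\[
\Phi\cap x|_{\fM^\circ}\in R,\qquad\Delta^K\cap x|_{\fM^\circ}=\Psi\Phi\cap x|_{\fM^\circ}.
\]
Since $\Psi$ is a polynomial in the Chern classes of the bundles $\cE_z$, it preserves $R$. This proves the first assertion. The second follows in the same way from Proposition \ref{prop:eta}.
\end{proof}

\begin{cor}\label{cor:scheme}
The conclusions of Theorem \ref{thm:main} hold on $M^\circ$ for every class in $\CH_*(M^\circ)_\Q$ and for every pure class in $\BM_*(M^\circ;\Q)$.
\end{cor}

\begin{proof}
Restriction to an open subset is surjective on Chow groups and on pure Borel--Moore homology. The same holds for quotient stacks of finite type, by passing to finite dimensional approximations.
So $x\times[B\Gm]$ extends from $\fM^\circ$ to $\fM^+$. Apply the theorem, and pull back along the smooth map $M^\circ\to\fM^\circ$.
\end{proof}

\begin{cor}
Let $I_n$ be the image of $\Delta^K$ on the pure homology of $M^\circ(n)$. The Hodge structure $I_n$ is a subquotient of a sum of Tate twists of tensor powers of $\mathrm{H}^*(S)$, and $\dim I_n$ is bounded by a polynomial in $n$.
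\end{cor}

\begin{proof}
Both properties hold for the tautological subspace. The first is clear from its definition.
For the second, note that $\cE$ is locally free on $S\times M^\circ$. So the tautological ring is generated by the K\"unneth components of $c_1(\cE),\ldots,c_r(\cE)$, whose number is independent of $n$.
Only monomials of degree at most $2\vdim M$ act non-trivially on the virtual class, and $\vdim M$ is linear in $n$.
\end{proof}

\subsection{Cohomological Donaldson--Thomas theory for local surfaces}
The stack $\mathbf{T}^*[-1]\fM$ parametrizes pairs $(E,\phi)$ with $\phi\colon E\to E\otimes\omega_S$ trace-free, that is, two-dimensional sheaves on $\Tot_S(\omega_S)$ with fixed determinant and centre of mass.
Let $\varphi$ be its Donaldson--Thomas perverse sheaf for the canonical orientation. The main theorem of \cite{Kin}, combined with Verdier duality, gives
\[
\mathrm{H}^i(\mathbf{T}^*[-1]\fM;\varphi)\cong\BM_{\vdim\fM-i}(\fM).
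\]
This comes from an isomorphism of complexes on $\fM$, so it is $\mathrm{H}^*(\fM)$-linear and compatible with open restriction. Let $\mathbf{1}$ be the element corresponding to $[\fM]^\vir$. Theorem \ref{thm:main} now takes the following form.

\begin{cor}\label{cor:DT}
For every $n$ and every $x\in\mathrm{H}^*(\mathbf{T}^*[-1]\fM;\varphi)$, there is a polynomial $P$ in the K\"unneth components of $\ch(\cE)$ such that $\Delta^Kx=P\cdot\mathbf{1}$ on $\mathbf{T}^*[-1]\fM^\circ$.
\end{cor}

\subsection{A Lefschetz theorem in rank two}

\begin{cor}\label{cor:lefschetz}
Let $r=2$, and let $K$ be as in Theorem \ref{thm:main}. Every pure class in $\BM_i(M^\circ;\Q)$ with $i\leq\vdim M-K$ is tautological.
\end{cor}

\begin{proof}
Take a smooth curve $D\in|kH|$ with $k$ odd and large compared with $n$. By \cite[Theorem 7.3.5]{HL}, restriction to $D$ maps $M^\circ$ to the projective moduli space $M_D$ of stable bundles with the odd determinant $L|_D$.
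For large $k$ we have $\mathrm{H}^1(E_1^\vee\otimes E_2(-D))=0$ for all $E_1,E_2\in M^\circ$, so this map is injective.
The space $\mathrm{H}^2(M_D;\Q)$ is spanned by the slant product of $c_2(\mathcal{E}nd)$ with $[D]$, by \cite{AB}. Hence $\eta$ is a non-zero multiple of the pullback of an ample class.

By Zariski's main theorem, $M^\circ$ is a dense open subset of a scheme $Y$ finite over $M_D$. Every irreducible component $Y_j$ has dimension $d_j\geq\vdim M$.
The pure homology of a projective variety is the image of its intersection homology \cite{Web}. So the pure part of $\BM_i(M^\circ)$ is the image of $\bigoplus_j\mathrm{IH}_i(Y_j)$.
By the hard Lefschetz theorem, $\mathrm{IH}_i(Y_j)$ lies in the image of the $(d_j-i)$-th power of the ample class, and $d_j-i\geq K$.
Thus every pure class of degree $i$ equals $\eta^K\cap x$ for a pure class $x$. Now apply Corollary \ref{cor:scheme}.
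\end{proof}

\begin{rem}\label{rem:enriques}
The constant $K$ cannot be taken to be zero. Let $S$ be a general Enriques surface, let $r=2$, and let $n$ be large.
Then $M$ is birational to a moduli space of torsion sheaves \cite{NY}, which has trivial canonical bundle \cite{Sac}.
A holomorphic volume form defines a non-zero pure class in $\BM_{\vdim M}(M^\circ;\mathbb{C})$. It is not tautological, because all tautological classes for an Enriques surface are of Hodge--Tate type.
\end{rem}

\end{document}
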